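\documentclass{amsart}

\usepackage{amssymb, amsmath, amsthm, enumerate, hyperref}
\usepackage[parfill]{parskip}
\usepackage[margin=1.2in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{theorema}{Theorem}
\renewcommand{\thetheorema}{\Alph{theorema}}
\newtheorem{corollarya}[theorema]{Corollary}
\newtheorem*{conjecture}{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Ob}{Ob}
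\DeclareMathOperator{\ob}{ob}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\ku}{\mathrm{ku}}
\newcommand{\KU}{\mathrm{KU}}
\newcommand{\Alg}{\mathrm{Alg}}
\newcommand{\foc}{\mathfrak{foc}}
\newcommand{\Hint}{\HH^1_{\mathrm{int}}}

\title{Deformations and outer automorphisms of blocks of group algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $B$ be a block of a finite group algebra $kG$, with $k$ algebraically closed of characteristic $p$. The non-vanishing of $\HH^1$ was first studied as a test of the Donald--Flanigan conjecture on deformations of $kG$. We work in the opposite direction, and obtain deformations and automorphisms from derivations.

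We show that the deformation theory of $\Z G$ is unobstructed for every finite group $G$. Consequently the Witt vector lift of $B$ has a versal deformation over a power series ring in $\dim\HH^1(B)$ variables. Our main tool is the group ring over connective $K$-theory, where the obstruction group vanishes by a theorem of Atiyah.

Using this, we prove that $\HH^1(B)\neq0$ if and only if $\Out(B)$ is infinite, and that in this case $B$ deforms to a non-isomorphic algebra. These conclusions apply to every modular group algebra, and to every non-simple block when $p>5$. For defect groups of exponent $p$ we determine all integrable derivations, and for elementary abelian defect groups we obtain nontrivial gradings, as predicted by Brou\'e's conjecture.
\end{abstract}

\maketitle

\section{Introduction}

Deformations of group algebras appear throughout representation theory, the best known being the Iwahori--Hecke algebras of Coxeter groups. In 1974 Donald and Flanigan conjectured that every finite group algebra can be deformed to a separable algebra, without changing the characteristic \cite{DF}. Such deformations have been constructed, for instance, for groups with cyclic or normal abelian Sylow subgroups \cite{Schaps,GS}, for dihedral blocks \cite{ES}, for most finite reflection groups \cite{GGS}, and for the quaternion group and some other metacyclic groups \cite{BG,GA}. These constructions rely on an explicit description of the algebra, which is not available for a general finite group.

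Let $G$ be a finite group and let $k$ be an algebraically closed field whose characteristic $p$ divides $|G|$. Gerstenhaber and Green observed that a separable deformation of $kG$ forces $\HH^1(kG)\neq0$ \cite{GG}. Fleischmann, Janiszczak, and Lempken verified this consequence by means of the classification of finite simple groups \cite{FJL}, and Linckelmann proposed a version for blocks \cite[Question 7.4]{LinSurvey}:

\begin{conjecture}[Linckelmann]
Every block $B$ of $kG$ whose defect groups are nontrivial satisfies $\HH^1(B)\neq0$.
\end{conjecture}

The conjecture is known for $p$-solvable groups \cite{Todea}, for symmetric groups \cite{BKL23}, for alternating groups \cite{ABR}, and for sporadic groups \cite{ARW}. Using the Batalin--Vilkovisky operator, Antrobus, Briggs, and Rubio y Degrassi proved it for blocks of maximal defect when $p>5$ \cite{ABR}. Antrobus has since proved it for all blocks when $p>5$, and for all blocks with abelian defect groups \cite{Antrobus}.

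These results are infinitesimal. In characteristic $p$ a derivation need not be tangent to a family of automorphisms \cite{FGM,BR}, and the implication of Gerstenhaber and Green gives no way back from derivations to deformations. In this paper we show that, for blocks, outer derivations always lead to both. Our starting point is a statement over the integers.

\begin{theorema}\label{thmA}
Let $G$ be a finite group and let $\gamma_1,\dots,\gamma_r$ be Hochschild $2$-cocycles of $\Z G$. Then there is an associative $\Z[[t_1,\dots,t_r]]$-bilinear product on $\Z G[[t_1,\dots,t_r]]$ such that
\[
a*b\equiv ab+\textstyle\sum_j t_j\gamma_j(a,b) \pmod{(t_1,\dots,t_r)^2}\qquad\text{for all } a,b\in \Z G.
\]
\end{theorema}

The usual obstruction group $\HH^3(\Z G)$ is the sum of the Schur multipliers of the centralisers $C_G(g)$, and in general it is nonzero. We deform instead the group ring of $G$ over the connective complex $K$-theory spectrum $\ku$. There the obstruction group is $\bigoplus_g\ku^3(BC_G(g))$, which vanishes by a theorem of Atiyah. No first order deformation is lost, because every integral cohomology class of degree two is the Chern class of a line bundle.

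Let $W$ be the ring of Witt vectors of $k$. From Theorem \ref{thmA} we obtain, for an arbitrary block, an analogue of the generic Hecke algebra. The number of its parameters is the dimension of the space of outer derivations.

\begin{theorema}\label{thmB}
Let $B$ be a block of $kG$, let $\Lambda$ be the corresponding block of $WG$, and set $h=\dim\HH^1(B)$.
\begin{enumerate}
\item There is a deformation $\cH$ of $\Lambda$ over $W[[t_1,\dots,t_h]]$ from which every deformation of $\Lambda$ over a power series ring $W[[x_1,\dots,x_r]]$ is obtained by substitution, up to equivalence.
\item The linear terms of $\cH/p\cH$ define $h$ linearly independent classes in $\HH^2(B)$.
\item In the completion at $B$ of the $W$-scheme of associative algebra structures, exactly one irreducible component contains $\Lambda$, and this component is formally smooth over $W$.
\end{enumerate}
\end{theorema}

The outer automorphism group of $\Lambda$ is always finite, by work of Eisele \cite{Eisele}. The smoothness in Theorem \ref{thmB} allows us to decide when this persists after reduction modulo $p$.

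\begin{theorema}\label{thmC}
A block $B$ of $kG$ satisfies $\HH^1(B)\neq0$ if and only if the algebraic group $\Out(B)$ has positive dimension. In this case $B$ has an integrable outer derivation, and a deformation over $k[[t]]$ which does not become isomorphic to $B$ over any field extension of $k((t))$.
\end{theorema}

Thus Linckelmann's conjecture is equivalent to the assertion that every non-simple block has infinitely many outer automorphisms. Combining Theorem \ref{thmC} with the results listed above, we deduce

\begin{corollarya}\label{corD}
If $p$ divides $|G|$, then $\Out(kG)$ is infinite and $kG$ deforms over $k[[t]]$ to a geometrically non-isomorphic algebra. The same holds for a block of $kG$ with nontrivial defect group $P$ in each of the following cases:
\begin{enumerate}
\item $p>5$.
\item $P$ is abelian.
\item $G$ is $p$-solvable, symmetric, alternating, or sporadic simple.
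\end{enumerate}
\end{corollarya}

This is a weak form of the Donald--Flanigan conjecture, valid for all finite groups. We do not claim that our deformations are separable in characteristic $p$.

In Section \ref{sec_exp} we compute the subspace $\Hint(B)\subseteq\HH^1(B)$ of integrable classes when the defect groups have exponent $p$.

\begin{theorema}\label{thmE}
Let $B$ be a block of $kG$ with a defect group $P$ of exponent $p$ and with fusion system $\FF$. There is an exact sequence
\[
0\to\Hint(B)\to\HH^1(B)\to\Hom(P/\foc(\FF),k)\to0,
\]
and so $\dim\Out(B)=\dim\HH^1(B)-\log_p|P:\foc(\FF)|$. If $Z(P)\not\subseteq[P,P]$, for example if $P$ is elementary abelian and nontrivial, then $B$ admits a nontrivial $\Z$-grading.
\end{theorema}

Here a grading is called nontrivial if the corresponding homomorphism $k^\times\to\Out(B)$ is nontrivial. Rouquier showed that Brou\'e's abelian defect group conjecture predicts such gradings, and constructed them in cases where a stable equivalence with the Brauer correspondent is available \cite{Rouquier}. Theorem \ref{thmE} requires no such equivalence. The classification of finite simple groups enters this paper only through the results quoted for Corollary \ref{corD}.

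\section{Background}

In this section we fix notation and recall what we need about blocks, Hochschild cohomology, and automorphism groups.

Throughout, $k$ is algebraically closed of characteristic $p>0$, and $K$ is the fraction field of $W$. We fix a block $B=kGb$ with defect group $P$. Block idempotents and their lifts are denoted by the same letter, so that $\Lambda=WGb$. We set
\[
n=\dim B,\qquad \ell=n-\dim Z(B),\qquad N=n^2-\ell,\qquad h=\dim\HH^1(B),\qquad d=\dim\Out(B).
\]
For $g\in G$ we write $g_p$ for its $p$-part and $\widehat C_g$ for its class sum. Over any coefficient ring, $\tau$ is the linear form taking the coefficient of $1\in G$, and $\pr_U$ is the projection onto the span of $U\subseteq G$. The Brauer homomorphism of the subgroup generated by a $p$-element $y$ is written $\Br_y$, and $\omega_e$ is the central character of a block $e$, with values in $k$. A \emph{$B$-Brauer element} is a pair $(y,e)$ consisting of a $p$-element $y$ and a block $e$ of $kC_G(y)$ with $\Br_y(b)e=e$.

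We use the following standard facts; see \cite{Navarro,Thevenaz,LinBook}, and \cite[(61)]{Kulshammer} for the last part of (B2).
\begin{enumerate}
\item[(B1)] If $e$ is a block of $kH$ with defect group $Q$, then there is a $p$-regular $s\in H$ such that $Q$ is a Sylow $p$-subgroup of $C_H(s)$ and $\omega_e$ is nonzero on the class sum of $s$.
\item[(B2)] The ordinary characters in $e$ vanish on elements whose $p$-part is not conjugate into $Q$. The idempotent $e$ is supported on $p$-regular elements, and multiplication by $e$ commutes with the projection of $Z(kH)$ onto any $p$-section.
\item[(B3)] A source idempotent $i\in\Lambda^P$ determines, for each $y\in P$, a unique block $e_y$ with $\Br_y(i)\in kC_G(y)e_y$. It also determines the fusion system $\FF$ on $P$. Every $B$-Brauer element is conjugate to some $(y,e_y)$ such that $C_P(y)$ is a defect group of $e_y$.
\item[(B4)] There is a $\Lambda$-lattice $M$ with $\rk(iM)$ prime to $p$. Indeed, $iBi$ has a simple module of dimension prime to $p$, and the decomposition map is surjective.
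\end{enumerate}

\subsection{Hochschild cohomology}

For a commutative ring $R$, with $G$ acting on $RG$ by conjugation, we have the centraliser decomposition
\[
\HH^*(RG)\cong\rH^*(G,RG)\cong\bigoplus_{[g]}\rH^*(C_G(g),R).
\]
The $g$-component of a derivation $D$ is the homomorphism $\phi_g\colon C_G(g)\to R$ sending $y$ to the coefficient of $g$ in $D(y)y^{-1}$. The Batalin--Vilkovisky operator $\Delta\colon\HH^1(RG)\to Z(RG)$ is defined by $\tau(\Delta(D)a)=\tau(D(a))$. It commutes with multiplication by block idempotents, and taking $a=g^{-1}$ gives
\begin{equation}\label{eq_BV}
\Delta(D)=-\sum_{g\in G}\phi_g(g)\,g;
\end{equation}
compare \cite{BKL21} and \cite[Section 2]{ABR}.

\begin{lemma}\label{lem_HH}
The $W$-module $\HH^2(\Lambda)$ has finite length and is minimally generated by $h$ elements. The Bockstein map $\beta$ identifies $\HH^1(B)$ with the kernel of $p$ on $\HH^2(\Lambda)$, and $\HH^2(\Lambda)/p$ embeds in $\HH^2(B)$. The $2$-cocycles of $\Lambda$ form a free $W$-module of rank $N$, and the $2$-coboundaries of $B$ form a space of dimension $N-h$.
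\end{lemma}

\begin{proof}
By the centraliser decomposition, $\HH^1(\Lambda)=0$ and $\HH^2(\Lambda)$ has finite length. The first two sentences now follow from the long exact sequence of $0\to\Lambda\xrightarrow{p}\Lambda\to B\to0$. For the last, note that $\Der(\Lambda)\cong\Lambda/Z(\Lambda)$ has rank $\ell$, and that $\Der(B)$ has dimension $\ell+h$.
\end{proof}

\subsection{Automorphisms}

We regard $\Aut(B)$ as a reduced algebraic group. The inner automorphisms form a closed subgroup of dimension $\ell$, so $\dim\Aut(B)=\ell+d$. A derivation $D$ is \emph{integrable} if $B[[t]]$ has a $k[[t]]$-algebra automorphism of the form $1+tD+\cdots$. These automorphisms are $k[[t]]$-points of the smooth group $\Aut(B)$, so the integrable derivations form its Lie algebra. Hence
\begin{equation}\label{eq_int}
\dim\Hint(B)=d.
\end{equation}

\section{Group rings over connective $K$-theory}

In this section we prove Theorem \ref{thmA}. Ring spectra are used nowhere else in the paper. Commutative rings here are $\mathbb{E}_\infty$-rings, algebras are $\mathbb{E}_1$-algebras, and tensor products are derived. Ordinary rings are identified with their Eilenberg--Mac Lane spectra, and $\ku\to\Z$ is the truncation map.

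The formalism is Lurie's. The idea of placing obstructions in the odd homotopy of an even theory is familiar from the construction of $A_\infty$-structures by Robinson and Angeltveit \cite{Robinson,Angeltveit}. We quote three results.
\begin{enumerate}
\item[(H1)] Let $R=R'\times_QR''$ be a pullback of connective commutative rings, with $R'\to Q$ and $R''\to Q$ surjective on $\pi_0$. Then base change is an equivalence $\mathrm{Mod}^{\rm cn}_R\simeq \mathrm{Mod}^{\rm cn}_{R'}\times_{\mathrm{Mod}^{\rm cn}_Q}\mathrm{Mod}^{\rm cn}_{R''}$ of $\infty$-categories of connective modules \cite[Theorem 16.2.0.2]{SAG}.
\item[(H2)] Let $A$ be an algebra over a commutative ring $S$, and let $\Omega_A$ be the fibre of the multiplication $A\otimes_SA\to A$. For a bimodule $L$, the space of $S$-algebra sections of the trivial square-zero extension $A\oplus L\to A$ is the space of bimodule maps $\Omega_A\to L$ \cite[\S7.3.4 and Theorem 7.3.5.1]{HA}.
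\item[(H3)] For a finite group $H$, the groups $\KU^j(BH)$ vanish for odd $j$ \cite{Atiyah,AS}.
\end{enumerate}

\begin{lemma}\label{lem_ku}
If $H$ is a finite group, then $\ku^3(BH)=0$ and $\ku^2(BH)\to\rH^2(H,\Z)$ is surjective.
\end{lemma}

\begin{proof}
The cofibre $T$ of $\ku\to\KU$ has homotopy in degrees at most $-2$, with $\pi_{-2}T=\Z$. Thus $T^2(BH)=\rH^0(BH,\Z)=T^2(\mathrm{pt})$. In the exact sequence
\[
\KU^2(BH)\to T^2(BH)\to\ku^3(BH)\to\KU^3(BH)
\]
the first map is therefore surjective, and the last group is zero by (H3). For the second claim, every class in $\rH^2(H,\Z)$ is pulled back from the generator of $\rH^2(\mathbb{CP}^\infty,\Z)$, and this generator lifts to the complex orientation of $\ku$.
\end{proof}

\begin{definition}
Let $S$ be $\ku$ or $\Z$, and let $S[G]=S\otimes\Sigma^\infty_+G$. For a connective augmented commutative $S$-algebra $R$, let $\Def_S(R)$ be the space of connective $R$-algebras $A'$ equipped with an equivalence of $S$-algebras $S\otimes_RA'\simeq S[G]$.
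\end{definition}

The space $\Def_S(S)$ is contractible. Since base change is symmetric monoidal, (H1) shows that $\Def_S$ takes pullbacks of augmented algebras, of the kind considered there, to pullbacks of spaces.

We also use Nakayama's lemma: if the kernel of $\pi_0R\to\pi_0S$ is nilpotent, then a connective $R$-module $L$ with $S\otimes_RL=0$ is zero. This is seen by considering the lowest nonzero homotopy group of $L$.

\begin{lemma}\label{lem_tangent}
For $j\geq0$ there are bijections, compatible with base change along $\ku\to\Z$,
\[
\pi_0\Def_S(S\oplus\Sigma^jS^{\oplus r})\cong\bigoplus_{[g]}S^{j+2}(BC_G(g))^{\oplus r}.
\]
\end{lemma}

\begin{proof}
Write $A=S[G]$ and $I=\Sigma^jS^{\oplus r}$. From $S\oplus I=S\times_{S\oplus\Sigma I}S$ we obtain $\Def_S(S\oplus I)\simeq\Omega\Def_S(S\oplus\Sigma I)$. The loop space is the space of endomorphisms of the algebra $(S\oplus\Sigma I)\otimes_SA$ lying over the identity of $A$, since all of these are invertible by Nakayama's lemma. By adjunction it is the space of sections of $A\oplus(\Sigma I\otimes_SA)\to A$. Hence (H2) gives
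\[
\pi_0\Def_S(S\oplus I)\cong\Ext^1(\Omega_A,I\otimes_SA)\cong\Ext^2(A,I\otimes_SA),
\]
where $\Ext$ is taken in bimodules. The second isomorphism holds because $\Ext^m(A\otimes_SA,I\otimes_SA)=\pi_{-m}(I\otimes_SA)$ vanishes for $m>0$.

A bimodule is an $S$-module with an action of $G\times G$, and $A$ is induced from the trivial module of the diagonal subgroup. So $\Ext^m(A,A)=\pi_{-m}(A^{hG})$ for the conjugation action. For this action $A$ is the finite sum, over conjugacy classes, of the modules coinduced from the trivial $C_G(g)$-module $S$. Thus $\Ext^m(A,A)=\bigoplus_{[g]}S^m(BC_G(g))$. Each step is natural in $S$.
\end{proof}

\begin{lemma}\label{lem_tower}
Fix $r\geq1$. There is a tower $\cdots\to R_2\to R_1\to R_0=\ku$ of connective augmented commutative $\ku$-algebras, inducing on $\pi_0$ the tower of rings $\Z[t_1,\dots,t_r]/(t_1,\dots,t_r)^{m+1}$, such that $R_1\simeq\ku\oplus\ku^{\oplus r}$ and
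\[
R_m\simeq R_{m-1}\times_{\ku\oplus\Sigma I_m}\ku\qquad\text{for } m\geq 1,
\]
where $I_m$ is a finite sum of copies of $\ku$.
\end{lemma}

\begin{proof}
We work with $\mathbb{N}$-graded $\ku$-modules, and forget the grading at the end. The objects concentrated in weights greater than $m$ form a tensor ideal, so a graded commutative algebra $R$ has a truncation $R\to R_{\leq m}$. If $R$ consists of $\ku$ in weight $0$ and a module $L$ in weight $m$, then $R$ is the trivial square-zero extension $\ku\oplus L$. Indeed, the truncated free commutative algebra on $L$ maps by an equivalence to both.

Grade the monoid algebra $\ku[\mathbb{N}^r]$ by total degree. Let $R_m=\ku[\mathbb{N}^r]_{\leq m}$, and let $I_m$ be its part of weight $m$. The statements about $\pi_0$ and $R_1$ are then clear. Set $Q=(R_{m-1}\otimes_{R_m}\ku)_{\leq m}$. The fibre of $R_m\to R_{m-1}$ is $I_m$, and it maps by an equivalence to the fibre $(I_m\otimes_{R_m}\ku)_{\leq m}$ of $\ku\to Q$. Hence $R_m\simeq R_{m-1}\times_Q\ku$. Moreover $Q$ consists of $\ku$ in weight $0$ and $\Sigma I_m$ in weight $m$, so $Q\simeq\ku\oplus\Sigma I_m$.
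\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Write $(t)=(t_1,\dots,t_r)$. The cocycles $\gamma_j$ define a deformation $A_1'$ of $\Z G$ over $\Z[t]/(t)^2$, which is automatically unital. This is a point of $\Def_\Z(\Z\oplus\Z^{\oplus r})$. By Lemmas \ref{lem_ku} and \ref{lem_tangent} it lifts to a point $A_1$ of $\Def_{\ku}(R_1)$, and then $\pi_0A_1\cong A_1'$.

By Lemma \ref{lem_tower} and (H1), the space $\Def_{\ku}(R_m)$ is a fibre of
\[
\Def_{\ku}(R_{m-1})\to\Def_{\ku}(\ku\oplus\Sigma I_m).
\]
The target is connected, by Lemmas \ref{lem_ku} and \ref{lem_tangent}. So we may successively choose $A_m$ in $\Def_{\ku}(R_m)$ with $R_{m-1}\otimes_{R_m}A_m\simeq A_{m-1}$.

Lifts to $\pi_0A_m$ of the elements of $G$ define a map $R_m^{\oplus|G|}\to A_m$, which is an equivalence by Nakayama's lemma. Thus $\pi_0A_m$ is an ordinary associative algebra, free of rank $|G|$ over $\Z[t]/(t)^{m+1}$, and it reduces to $\pi_0A_{m-1}$. The inverse limit of these algebras is free over $\Z[[t]]$ and reduces to $A_1'$ modulo $(t)^2$. Lifting the basis $G$ of $A_1'$ gives a product of the required form.
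\end{proof}

\begin{remark}
Theorem \ref{thmA} is false with $k$ in place of $\Z$. For $p>3$ consider the group algebra $k[x,y,z]/(x^p,y^p,z^p)$ of an elementary abelian group. The alternating biderivation with $\{x,y\}=y$, $\{y,z\}=x$ and $\{z,x\}=0$ is a $2$-cocycle. It fails the Jacobi identity, and so it is obstructed.
\end{remark}

\section{The versal deformation of a block}

In this section we deduce Theorem \ref{thmB}.

\begin{notation}
Let $\mathcal{C}=\Hom_W(\Lambda\otimes_W\Lambda,\Lambda)$, and let $\mu\in\mathcal{C}$ be the product of $\Lambda$. Associativity defines a closed subscheme $\Alg$ of the affine space on $\mathcal{C}$, with a $W$-point $\mu$ and a $k$-point $\bar\mu$. The module $\mathcal{Z}\subseteq\mathcal{C}$ of cocycles is the kernel of a map of free $W$-modules, so we may write $\mathcal{C}=\mathcal{Z}\oplus\mathcal{V}$. Using Lemma \ref{lem_HH}, choose a basis $\gamma_1,\dots,\gamma_N$ of $\mathcal{Z}$ whose first $h$ elements generate $\HH^2(\Lambda)$.
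\end{notation}

\begin{proposition}\label{prop_family}
There is an associative product on $\Lambda[[s_1,\dots,s_N]]$ of the form
\[
\mu_s=\mu+\textstyle\sum_j s_j\gamma_j+\psi(s),
\]
where $\psi(s)\in\mathcal{V}[[s]]$ has no terms of degree less than two. Every associative product $\nu\in\mathcal{C}[[x_1,\dots,x_r]]$ with constant term $\mu$ is equal to $\mu_{f(x)}$, where $f_j(x)$ is the $\gamma_j$-coordinate of $\nu-\mu$.
\end{proposition}

\begin{proof}
Extend the $\gamma_j$ by zero to cocycles of $WG=\Lambda\times WG(1-b)$. Since $W$ is flat over $\Z$, they are $W$-linear combinations of cocycles of $\Z G$. Theorem \ref{thmA} and a linear substitution therefore give a deformation $A$ of $WG$ over $W[[s]]$ with linear term $\sum s_j\gamma_j$. Lift $b$ to an idempotent $b'\in A$. By Nakayama's lemma $b'A(1-b')=0=(1-b')Ab'$, so $b'$ is central. In a suitable basis, $Ab'$ is a deformation of $\Lambda$ with linear term $\sum s_j\gamma_j$. The $\gamma_j$-coordinate of its product minus $\mu$ has the form $s_j+\cdots$. Taking these coordinates as new variables gives $\mu_s$.

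The associative products $\nu$ and $\mu_{f(x)}$ both have constant term $\mu$. If they differ, then the coefficients of the terms of lowest degree in their difference are cocycles. But these coefficients lie in $\mathcal{V}$, so they vanish, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Let $\cH$ be obtained from $\mu_s$ by setting $s_j=t_j$ for $j\leq h$ and $s_j=0$ otherwise.

(1) Suppose that a deformation agrees in degrees less than $m$ with the one obtained from $\cH$ by a substitution $t=t(x)$. In degree $m$ the coefficients of their difference are cocycles, hence combinations of $\gamma_1,\dots,\gamma_h$ and coboundaries. We remove the former by altering $t(x)$ in degree $m$, and the latter by a change of basis congruent to the identity modulo $(x)^m$. This process converges.

(2) The classes of $\gamma_1,\dots,\gamma_h$ form a basis of $\HH^2(\Lambda)/p$, which embeds in $\HH^2(B)$.

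(3) Let $\mathcal{R}$ be the completed local ring of $\Alg$ at $\bar\mu$, and let $\mathfrak{q}$ be the kernel of the map $\mathcal{R}\to W$ given by $\mu$. The product $\mu_s$ defines a surjection $\mathcal{R}\to W[[s]]$. The local ring $\mathcal{R}_{\mathfrak q}$ has tangent space $K\otimes_W\mathcal{Z}$, of dimension $N$. It maps onto the regular local ring $W[[s]]_{(s)}$, also of dimension $N$, so this map is an isomorphism. Therefore the kernel of $\mathcal{R}\to W[[s]]$ is the unique minimal prime contained in $\mathfrak{q}$.
\end{proof}

\section{Outer derivations and outer automorphisms}

In this section we prove Theorem \ref{thmC}. We first show that if $\Out(B)$ is finite, then the automorphism scheme of $\Lambda$ is flat at the identity. We then show that, in this situation, its nearby points in characteristic zero are inner.

\begin{notation}\label{not_A}
Let $X$ be an $n\times n$ matrix of variables, and view $1+X$ as a linear automorphism of $\Lambda[[X]]$. For a linear automorphism $\alpha$ write $\alpha^*\mu=\alpha^{-1}\circ\mu\circ(\alpha\otimes\alpha)$. By Proposition \ref{prop_family} there are $f_1,\dots,f_N\in W[[X]]$, without constant term, such that
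\begin{equation}\label{eq_orbit}
(1+X)^*\mu=\mu_{f(X)}.
\end{equation}
A specialisation of $1+X$ preserves $\mu$ exactly when all the $f_j$ vanish. Hence
\[
\cA=W[[X]]/(f_1,\dots,f_N)
\]
is the completed local ring of the automorphism scheme of $\Lambda$ at the identity of $B$.
\end{notation}

The point is that $N$ equations suffice. The passage from a count of equations to flatness is modelled on the theory of Galois deformation rings \cite{KW}. The last paragraph of the next proof is the argument of \cite[Theorem 1.5]{Antrobus}, with coefficients in $W/p^m$.

\begin{proposition}\label{prop_flat}
If $\Out(B)$ is finite, then $p$ is not a zero divisor in $\cA$, and the following holds:
\begin{equation}\tag{$*$}\label{star}
\text{if $(y,e)$ is a $B$-Brauer element and $Q$ is a defect group of $e$, then $y\in[Q,Q]$.}
\end{equation}
\end{proposition}

\begin{proof}
We have $\dim\cA/p\cA=\dim\Aut(B)=\ell=n^2-N$. Since $W[[X]]$ is regular of dimension $n^2+1$, the sequence $f_1,\dots,f_N,p$ is regular. This proves the first claim.

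The trace of the regular representation of $\Lambda$ is $|G|\tau$, and it is preserved by the algebra automorphism $1+X$ of $\cA\otimes_W\Lambda$. As $|G|$ is not a zero divisor in $\cA$, this automorphism preserves $\tau$. If $D$ is a derivation of $\Lambda/p^m\Lambda$, then $1+\varepsilon D$ is a specialisation of $1+X$ over $(W/p^m)[\varepsilon]/(\varepsilon^2)$. Therefore $\tau\circ D=0$, that is, $\Delta(D)=0$.

Suppose that $y\notin[Q,Q]$, and write $C=C_G(y)$. Choose $s\in C$ as in (B1) for the block $e$, let $\sigma$ be its class sum in $kC$, and put $g=ys$. Then $Q$ is a Sylow $p$-subgroup of $C_G(g)$. Choose a homomorphism $Q\to\Z/p^m$ which is nonzero on $y$. As $y$ is central in $C_G(g)$, composing with the transfer gives $\phi\colon C_G(g)\to\Z/p^m$ with $\phi(g)\neq0$. By \eqref{eq_BV} there is a derivation $D$ of $\Lambda/p^m\Lambda$ with $\Delta(D)=-\phi(g)\widehat C_gb$. By (B2), the projection of $\Br_y(\widehat C_gb)e$ onto the $p$-section of $y$ in $C$ is $y\sigma e\neq0$. So $\widehat C_gb$ is nonzero modulo $p$, and $\Delta(D)\neq0$, a contradiction.
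\end{proof}

In the next three statements $\varpi$ generates the maximal ideal of the coefficient ring, and unspecified congruences are modulo $\varpi$. We write $\OO$ for the ring of integers in a finite extension of $K$.

\begin{lemma}\label{lem_slice}
Let $R$ be a complete discrete valuation ring with residue field $k$, or a nonzero quotient of one. Let $\alpha\equiv1$ be an automorphism of the $R$-algebra $RG$, and let $y\neq1$ be a $p$-element with $\alpha(y^p)=y^p$. Write $C=C_G(y)$. Then there is a unit $u\equiv1$ such that $u\alpha(y)u^{-1}=yc$, where $c\in Z(RC)$ satisfies $c\equiv1$ and $c^p=1$.
\end{lemma}

\begin{proof}
Let $A$ be the centraliser of $y^p$ in $RG$. It is preserved by $\alpha$, and the group $Y=\langle y\rangle/\langle y^p\rangle$ acts on it by conjugation, permuting the basis of $\langle y^p\rangle$-orbit sums. The fixed basis elements are the elements of $C$. Thus $A=RC\oplus F$ as $RC$-bimodules, where $F$ is a free $RY$-module.

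Suppose that $\alpha(y)=w+\varpi^jay$, with $w\in RC$, $a\in F$, $j\geq1$ and $\varpi^j\neq0$. Then $w\equiv y$, and
\[
y^p=\alpha(y)^p\equiv w^p+\varpi^j\Big(\sum_{m=0}^{p-1}y^may^{-m}\Big)y^p\pmod{\varpi^{j+1}}.
\]
Comparing components in $F$, the sum vanishes modulo $\varpi$. As $F$ is free, $a\equiv a'-ya'y^{-1}$ for some $a'\in F$. Conjugation by $1-\varpi^ja'$ now moves $\alpha(y)$ into $RC+\varpi^{j+1}F$. By completeness, after conjugating by a unit $u\equiv1$ of $A$, we may assume that $\alpha(y)=yc$ with $c\in RC$. Clearly $c\equiv1$ and $c^p=1$.

Conjugation by $yc$ is a second action of $Y$ on $A$, and $\alpha$ is an isomorphism from the first action to the second. The second action preserves $RC$ and $F$. It is free on $F$, because it is free on $F/\varpi F$. By the Krull--Schmidt theorem it is trivial on $RC$, so $c$ is central.
\end{proof}

\begin{lemma}\label{lem_units}
Let $e$ be a block of a finite group $C$. If $c\in Z(\OO Ce)$ satisfies $c\equiv e$ and $c^p=e$, then $c$ is a scalar multiple of $e$.
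\end{lemma}

\begin{proof}
Write $\zeta_m$ for a primitive $m$th root of unity. The element $c$ is a combination of the central idempotents of the irreducible characters in $e$, with $p$th roots of unity as coefficients. So we may take $\OO=W[\zeta_{p^a}]$ with $a\geq1$, and the elements $c$ as in the statement form a finite $p$-group $U$. The Galois group $\Gamma$ of $K(\zeta_{p^a})$ over $K(\zeta_p)$ is a $p$-group acting on $U$. If the lemma fails, then some non-scalar $c\in U$ is fixed by $\Gamma$ up to scalars.

Extend $e$ to a $W$-basis of $Z(WCe)$, and let $v\equiv1$ be the $e$-coordinate of $c$. Then $c/v$ is fixed by $\Gamma$ and congruent to $e$, so $c/v=e+(\zeta_p-1)z$ with $z\in Z(W[\zeta_p]Ce)$. Since $e$ is a block, the eigenvalues of $z$ are all congruent modulo $\varpi$. The eigenvalues of $c$ are therefore $p$th roots of unity which are congruent modulo $(\zeta_p-1)\varpi$. So they are equal, and $c$ is a scalar, a contradiction.
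\end{proof}

The next result is a rigidity statement in the spirit of Weiss \cite{Weiss}, although we do not use his theorem.

\begin{proposition}\label{prop_inner}
If \eqref{star} holds, then every automorphism $\alpha\equiv1$ of the $\OO$-algebra $\OO\otimes_W\Lambda$ is conjugation by a unit congruent to $1$.
\end{proposition}

\begin{proof}
Extend $\alpha$ to $\OO G$ by the identity on the other blocks. We are free to compose $\alpha$ with conjugation by units congruent to $1$. We first show that, for each $p$-element $y$, such a unit conjugates $y$ to $\alpha(y)$.

Let $y\neq1$ and $C=C_G(y)$. By induction on the order of $y$ we may assume that $\alpha(y^p)=y^p$. By Lemmas \ref{lem_slice} and \ref{lem_units} we may then assume that
\[
\alpha(y)=yc,\qquad c=\textstyle\sum_f\xi_ff,\qquad \xi_f^p=1,
\]
where $f$ runs over the blocks of $\OO C$. We must show that $\xi_e=1$ for each block $e$. The pair $(y,e)$ is a Brauer element of some block $B'$ of $kG$. By (B3) and (B4) we may choose a defect group $P'$, a source idempotent $i$, and an $\OO G$-lattice $M$ for $B'$, such that $(y,e)=(y,e_y)$, the group $C_{P'}(y)$ is a defect group of $e$, and $p\nmid\rk(iM)$. Consider the homomorphism
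\[
\delta\colon P'\to\OO^\times,\qquad\delta(x)=\det(\alpha(x)\mid\alpha(i)M)\cdot\det(x\mid iM)^{-1}.
\]
If $B'\neq B$, then $\alpha$ is inner on this block and $\delta$ is trivial. If $B'=B$, then $y\in[P',P']$ by \eqref{star}. In both cases $\delta(y)=1$.

We now compute $\delta(y)$ in another way. The $f$ are orthogonal idempotents with sum $1$ in the centraliser $(\OO G)^y$. By the Krull--Schmidt theorem, $i$ is conjugate in $(\OO G)^y$ to an idempotent $j=\sum_fj_f$ with $j_f\in f(\OO G)^yf$. Replacing $i$ by $j$ does not change $\delta(y)$. Both $j$ and $\alpha(j)$ commute with $yc$. They are conjugate by the unit $j\alpha(j)+(1-j)(1-\alpha(j))\equiv1$, which also commutes with $yc$. Hence
\[
\delta(y)=\det(c\mid jM)=\textstyle\prod_f\xi_f^{\rk(j_fM)}.
\]
For $f\neq e$ we have $\Br_y(j_f)=0$, so modulo $\varpi$ the element $j_f$ is a relative trace from $\langle y^p\rangle$ to $\langle y\rangle$. Thus $p$ divides $\tr_M(j_f)=\rk(j_fM)$. It follows that $\delta(y)=\xi_e^{\rk(iM)}$, and so $\xi_e=1$.

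Finally, suppose that $\alpha\equiv1\pmod{\varpi^m}$, and let $D$ be the derivation of $kG$ induced by $(\alpha-1)/\varpi^m$. For a $p$-element $y$ write $\alpha(y)=uyu^{-1}$. Then $u$ commutes with $y$ modulo $\varpi^m$. As $\OO G$ is a permutation module under conjugation, $u$ is congruent modulo $\varpi^m$ to a unit of $(\OO G)^y$. We may therefore take $u=1+\varpi^ma$, and then $D(y)=ay-ya$ in $kG$. This gives $\phi_g(y)=0$ for every $g\in C_G(y)$. So each component $\phi_g$ of $D$ vanishes on all $p$-elements, and $D$ is inner. After conjugating by a unit congruent to $1$ modulo $\varpi^m$ we have $\alpha\equiv1\pmod{\varpi^{m+1}}$. The result follows by completeness.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
If $d>0$ then $h>0$ by \eqref{eq_int}. Suppose that $d=0$. Let $a_1,\dots,a_\ell$ be a basis of a complement to $Z(\Lambda)$ in $\Lambda$. Conjugation by $1+\sum u_ja_j$ defines a homomorphism
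\[
\iota\colon\cA\to W[[u_1,\dots,u_\ell]].
\]
It is surjective, because the inner derivations of $B$ defined by the $a_j$ are linearly independent.

Every maximal ideal $\mathfrak m$ of $\cA[1/p]$ comes from a local homomorphism $\cA\to\OO$, for some $\OO$. This corresponds to an automorphism $\alpha\equiv1$ of $\OO\otimes_W\Lambda$. By Propositions \ref{prop_flat} and \ref{prop_inner}, $\alpha$ is conjugation by a unit congruent to $1$. By successive approximation, this unit is the product of a central unit and an element $1+\sum u_ja_j$ with $u_j\in\varpi\OO$. So $\mathfrak m$ contains $\ker\iota$.

The local ring $\cA[1/p]_{\mathfrak m}$ has embedding dimension $\dim_K\Der(K\otimes_W\Lambda)=\ell$, and $\iota$ maps it onto a regular local ring of dimension $\ell$. Thus $\ker\iota$ vanishes after localising at each $\mathfrak m$, and hence after inverting $p$. As $p$ is not a zero divisor in $\cA$, the map $\iota$ is an isomorphism. Comparing tangent spaces modulo $p$ gives $\dim\Der(B)=\ell$, so $h=0$.

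Now suppose that $d>0$. There is an integrable outer derivation by \eqref{eq_int}. The orbit $O$ of $\bar\mu$ under $\mathrm{GL}(B)$ has dimension $n^2-\ell-d=N-d$. On the other hand, the special fibre of $\Alg$ has dimension at least $N$ at $\bar\mu$, since its completed local ring maps onto $k[[s_1,\dots,s_N]]$. So it contains an irreducible curve through $\bar\mu$ which is not contained in the closure of $O$. Normalising and completing this curve gives the required deformation.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corD}]
If $p$ divides $|G|$, then some block has nonzero $\HH^1$ by \cite{FJL}. Apply Theorem \ref{thmC} to this block, and leave the other blocks unchanged. The deformed algebra is not isomorphic to the group algebra, by uniqueness of the block decomposition. In the three listed cases $\HH^1(B)\neq0$: see \cite[Theorems 1.2 and 1.3]{Antrobus} for (1) and (2), and \cite[Corollary 1.4]{Todea}, \cite[Section 4]{ABR} and \cite[Theorem A]{ARW} for (3).
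\end{proof}

\section{Blocks with defect groups of exponent $p$}\label{sec_exp}

In this section we prove Theorem \ref{thmE}, by locating the obstructions to integrating derivations. The first two lemmas hold for every block.

\begin{definition}
Let $\rho$ be an automorphism of the $k[t]/(t^m)$-algebra $B[t]/(t^m)$ which is the identity modulo $t$. Choose a linear lift $\tilde\rho$ modulo $t^{m+1}$, and write $\tilde\rho(a)\tilde\rho(a')=\tilde\rho(aa')+t^m\gamma(a,a')$. The class of $\gamma$ in $\HH^2(B)$ is independent of the lift, and we denote it by $\ob(\rho)$.
\end{definition}

\begin{lemma}\label{lem_ob}
There is a subspace $\Ob(B)\subseteq\HH^2(\Lambda)/p$ of dimension $h-d$ which is spanned by classes of the form $\ob(\rho)$.
\end{lemma}

\begin{proof}
The reduced orbit $O$ of $\bar\mu$ is smooth of dimension $N-d$, and its tangent space $T$ at $\bar\mu$ contains the coboundaries. Let $\Ob(B)$ be the quotient of $T$ by the coboundaries. It has dimension $h-d$ by Lemma \ref{lem_HH}.

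Given $0\neq\gamma\in T$, choose an arc $\operatorname{Spec}k[[u]]\to O$ with tangent vector $\gamma$. The orbit map $\mathrm{GL}(B)\to O$ is flat, so after a finite extension $k[[u]]\subseteq k[[t]]$ the arc lifts to an arc $\tilde\rho$ through the identity. Then
\[
\tilde\rho^*\bar\mu\equiv\bar\mu+\lambda t^m\gamma\pmod{t^{m+1}}
\]
for some $m\geq1$ and $\lambda\in k^\times$. So $\tilde\rho$ reduces modulo $t^m$ to an automorphism $\rho$ with $\ob(\rho)=\lambda[\gamma]$. By \eqref{eq_orbit} we also have $\tilde\rho^*\bar\mu=\bar\mu+\sum f_j\gamma_j+\psi(f)$ for certain $f_j\in k[[t]]$. The $f_j$ must be divisible by $t^m$, and then $\psi(f)$ is divisible by $t^{2m}$. Hence $\gamma\in\mathcal{Z}/p\mathcal{Z}$.
\end{proof}

\begin{notation}
Let $x\in G$ have order $p$, and write $C=C_G(x)$. For $j=1,2$, restriction to $\langle x\rangle$ followed by $\pr_C$ gives a map
\[
\HH^j(B)\subseteq\rH^j(G,kG)\to\rH^j(\langle x\rangle,kC)\cong kC,\qquad\eta\mapsto\eta_x.
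\]
Explicitly, for a derivation $D$ and a $2$-cocycle $\gamma$, extended by zero to $kG$,
\[
D_x=\pr_C(D(x)x^{-1})=\sum_{g\in C}\phi_g(x)g,\qquad\gamma_x=\pr_C\Big(\sum_{m=0}^{p-1}\gamma(x^m,x)x^{-m-1}\Big).
\]
The construction is compatible with conjugation in $G$, so $\eta_x$ is central in $kC$. It lies in $kC\Br_x(b)$, since $b-\Br_x(b)$ is a trace from the trivial subgroup and so annihilates $\rH^j(\langle x\rangle,kG)$. Naturality of the Bockstein gives $(\beta D)_x=\pm D_x$.
\end{notation}

\begin{lemma}\label{lem_powers}
For every $\rho$, the element $\ob(\rho)_x$ is a $p$th power in $Z(kC)$. If $D$ is integrable, then $D_x^p=0$.
\end{lemma}

\begin{proof}
Extend $\rho$ by the identity on the other blocks, and choose a lift with $\tilde\rho(1)=1$. Then $\tilde\rho(x)^p=1+t^ma$, where $\pr_C(a)=\ob(\rho)_x$. The element $a$ is unchanged if $\tilde\rho(x)$ is conjugated by a unit congruent to $1$ modulo $t$. If $\tilde\rho(x)$ is altered by a multiple of $t^m$, then $a$ changes by an element $\sum_jx^ja'x^{-j}$, which is killed by $\pr_C$. By Lemma \ref{lem_slice} we may therefore replace $\tilde\rho(x)$ by $xc$, where $c=\sum c_jt^j$ with $c_j\in Z(kC)$. Now $\ob(\rho)_x$ is the coefficient of $t^m$ in $c^p=\sum c_j^pt^{pj}$.

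If $D$ is integrable, apply Lemma \ref{lem_slice} to an automorphism $1+tD+\cdots$ modulo $t^{p+1}$. Then $c_1=D_x$, and $c^p=1$ gives $D_x^p=0$.
\end{proof}

The following lemma belongs to K\"ulshammer's theory of $p$-power maps \cite{Kulshammer}. We include a proof.

\begin{lemma}\label{lem_nil}
Let $e$ be a block of $kH$ whose defect groups have exponent at most $p$. Then $z^p=0$ for every nilpotent $z\in Z(kHe)$.
\end{lemma}

\begin{proof}
Let $q>1$ be a power of $p$, let $w\in H$ be a $p$-element, and let $s\in C_H(w)$ be $p$-regular. Write $a=\Br_w(z)s^{-1}=\sum a_uu$. The coefficient of $ws^q$ in $z^q$ is the coefficient of $w$ in $a^q$. Modulo commutators in $kC_H(w)$ we have $a^q\equiv\sum a_u^qu^q$, and $w$ is central, so this coefficient is $(\sum_{u^q=w}a_u)^q$.

The element $a$ lies in a sum of blocks of $kC_H(w)$ whose defect groups have exponent at most $p$. By (B2), the coefficients of $a$ sum to zero over any conjugacy class of elements of order divisible by $p^2$. Our coefficient is therefore zero if $w\neq1$, and it is $(\sum_{u^p=1}a_u)^q$ if $w=1$. The latter vanishes for large $q$, and hence also for $q=p$.
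\end{proof}

For the rest of the section we assume that $P$ has exponent $p$. Let $L_{\rm nil}$ be the space of those $D\in\HH^1(B)$ for which $D_x$ is nilpotent for every $x$ of order $p$. Let $L_{\rm ss}$ be the space of those $D$ for which every $D_x$ is a linear combination of block idempotents of $kC_G(x)$.

\begin{proposition}\label{prop_split}
We have $\Hint(B)=L_{\rm nil}$ and $\HH^1(B)=\Hint(B)\oplus L_{\rm ss}$. Moreover $\Delta(L_{\rm ss})=0$.
\end{proposition}

\begin{proof}
Since $b$ is a relative trace from $P$, the conjugation modules $\Lambda$ and $B$ are relatively $P$-projective. Restriction to $P$ is therefore injective on their cohomology. This has two consequences. First, $D\in\HH^1(B)$ is determined by the elements $D_x$ with $1\neq x\in P$, so $L_{\rm nil}\cap L_{\rm ss}=0$. Second, $\HH^2(\Lambda)$ embeds in a sum of groups $\rH^2(C_P(g),W)=\Hom(C_P(g),K/W)$, so it is killed by $p$. Thus $\beta\colon\HH^1(B)\to\HH^2(\Lambda)/p$ is an isomorphism.

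By Lemmas \ref{lem_powers} and \ref{lem_nil} we have $\Hint(B)\subseteq L_{\rm nil}$ and $\beta^{-1}\Ob(B)\subseteq L_{\rm ss}$. These subspaces have dimensions $d$ and $h-d$, by \eqref{eq_int} and Lemma \ref{lem_ob}. So both inclusions are equalities, and the first claim follows.

Let $D\in L_{\rm ss}$. By \eqref{eq_BV} the coefficient of $g$ in $\Delta(D)$ is $-\phi_g(g_p)$. This is zero if $g_p=1$. If $g_p$ has order $p$, it is the coefficient of $g$ in $-D_{g_p}$, which is zero as block idempotents are supported on $p$-regular elements. If $g_p$ has larger order, it is zero by (B2), since $\Delta(D)\in Z(B)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmE}]
Choose $i$ and $M$ as in (B3) and (B4), and reduce them modulo $p$. The linear form $\lambda(a)=\tr_M(ia)/\dim(iM)$ on $kG$ is invariant under conjugation by $P$. It therefore induces
\[
\theta\colon\HH^1(B)\to\Hom(P,k),\qquad\theta(D)(x)=\lambda(D(x)x^{-1}).
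\]
We claim that $\theta(D)(x)=\omega_{e_x}(D_x)$ for $1\neq x\in P$. As $\langle x\rangle$ acts freely on $G\smallsetminus C_G(x)$, the difference $D(x)x^{-1}-D_x$ has the form $a-xax^{-1}$. So $\theta(D)(x)=\lambda(D_x)$. The element $v=i(D_x-\omega_{e_x}(D_x))i$ commutes with $x$, and $\Br_x(v)$ is nilpotent. For a large power $q$ of $p$, the element $v^q$ is thus a trace from the trivial subgroup to $\langle x\rangle$. Hence $\tr_M(v)^q=\tr_M(v^q)=0$, which proves the claim.

By the claim, $\theta(D)$ is constant on $\FF$-conjugacy classes, and so it vanishes on $\foc(\FF)$. The claim and (B3) also show that $\ker\theta=L_{\rm nil}$, which is $\Hint(B)$ by Proposition \ref{prop_split}.

For surjectivity we use Puig's hyperfocal subalgebra \cite{Puig}. It gives a grading of $iBi$ by the group $P/\foc(\FF)$, in which $ix$ is homogeneous of degree $x\,\foc(\FF)$ for each $x\in P$. So any $\phi\in\Hom(P/\foc(\FF),k)$ defines a derivation of $iBi$ sending $ix$ to $\phi(x)ix$. By Morita invariance this is the restriction of a derivation $D$ of $B$ with $D(i)=0$, and then $\theta(D)=\phi$. This establishes the exact sequence, and the dimension formula follows from \eqref{eq_int}.

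Now let $x\in Z(P)\smallsetminus[P,P]$. Choose $s$ as in (B1) for $B$, and set $g=xs$. Then $P$ is a Sylow $p$-subgroup of both $C_G(s)$ and $C_G(g)$. Let $\chi$ be an irreducible character of height zero in $B$. The numbers $|G:C_G(s)|/\chi(1)$ and $|G:C_G(g)|/\chi(1)$ are $p$-adic units, and $\chi(g)$ and $\chi(s)$ have the same image in $k$. Since $\omega_b(\widehat C_s)\neq0$, it follows that $\omega_b(\widehat C_g)\neq0$.

As $P/[P,P]$ is elementary abelian, the transfer provides a homomorphism $C_G(g)\to k$ which is nonzero on $g$. By \eqref{eq_BV} there is a derivation $D$ of $B$ with $\omega_b(\Delta(D))\neq0$. By Proposition \ref{prop_split} we may take $D$ to be integrable.

For $\alpha\in\Aut(B)$ there is a unique unit $z_\alpha\in Z(B)$ with $\tau(\alpha(a))=\tau(z_\alpha a)$ for all $a\in B$. The map $\kappa(\alpha)=\omega_b(z_\alpha)$ is an algebraic character of $\Aut(B)$, trivial on inner automorphisms. Its differential takes $D$ to $\omega_b(\Delta(D))\neq0$. So $\kappa$ is nontrivial on the identity component, and hence on a maximal torus. A cocharacter on which $\kappa$ is nontrivial defines the required grading.
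\end{proof}

We end with a consequence for the question, going back to \cite{FGM}, of when every derivation is integrable. This holds exactly when the automorphism scheme is smooth.

\begin{corollary}
Suppose that the Sylow $p$-subgroups of $G$ have exponent $p$. Then every derivation of the principal block of $kG$ is integrable if and only if $G$ has no normal subgroup of index $p$.
\end{corollary}

\begin{proof}
Here $\foc(\FF)=P\cap[G,G]$ by the focal subgroup theorem, so this follows from Theorem \ref{thmE}.
\end{proof}

\end{document}
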